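\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}

\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Pic}{\operatorname{Pic}}

\begin{document}

\title{Brill--Noether loci and Grassmannian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the locus of curves of genus $g$ carrying a linear series of degree $d$ and dimension $r$ is irreducible whenever the Brill--Noether number $\rho$ is negative and $g$ is large compared with $|\rho|$, uniformly in $r$ and $d$. The proof pulls back Schubert varieties by the Krichever map, and it shows also that loci of Weierstrass points of small weight are irreducible.
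\end{abstract}

\maketitle

\section{Introduction}

We count the irreducible components of the loci that the Schubert varieties of the Sato Grassmannian cut out on moduli spaces of complex curves. To a curve $C$, a point $P$ and a line bundle $L$, the Krichever construction attaches the space of Laurent expansions at $P$ of the sections of $L$ over $C\setminus P$. The Schubert cell containing this space records the numbers $h^0(L(-aP))$. Liou and Schwarz \cite{LS} pulled Schubert classes back along this map, equivariantly for the rotation of the local coordinate. They expressed the result through Hodge classes and $\psi$; under a general position hypothesis it is the class of a Weierstrass cycle. We apply the same map to a different question.

Rectangular partitions correspond to the Brill--Noether loci $\mc M^r_{g,d}\subset\mc M_g$, which consist of the curves having a line bundle of degree $d$ with $r+1$ independent sections. We assume $r\geq1$ and $g-d+r\geq2$. The locus is a proper subvariety when
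\[
\rho=g-(r+1)(g-d+r)
\]
is negative, and it is an old problem to decide when it is irreducible; see \cite[Question 1.2]{Pf} and the survey \cite{Vo}. For $r=1,2$ one can use the irreducibility of Hurwitz spaces and of Severi varieties \cite{Ha}. For arbitrary $r$, Eisenbud and Harris \cite{EH89} proved that there is only one divisorial component when $\rho=-1$. Steffen \cite{St} proved that every component has codimension at most $-\rho$, which completes that case. Codimension two is studied in \cite{Ed,CK}, and a component of codimension $-\rho$ is known to exist for $\rho\geq3-g$ \cite{Pf} (see also \cite{Te}). We know of no irreducibility theorem valid for all $r$ with $\rho\leq-3$.

We prove that $\mc M^r_{g,d}$ is irreducible, of codimension $-\rho$, as soon as
\[
\max(r+1,\,g-d+r)\geq5\cdot10^6\,|\rho|^3 .
\]
The left side is at least $\sqrt g$. Hence for every fixed $\rho<0$ the problem is settled in all sufficiently large genera, simultaneously for all $r$ and $d$. We prove also that the pointed curves with a given Weierstrass semigroup of weight $w$ form an irreducible family if $g\geq140\,w^{3/2}$. Earlier results of this kind concern very small weights \cite{EH89} or small genera \cite{Bu}.

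The proof rests on the fact that any two subvarieties of small codimension in $\mc M_{g,n}$ intersect. If the first row of a partition is almost as long as the genus, the line bundle is determined by a few points of the curve. Two components of the preimage of the Schubert variety must then meet. They cannot meet unless they coincide, because Schubert varieties are normal and the Krichever map is transversal to them in small codimension. A rectangle is reduced to this case by splitting off elliptic curves and changing the order in which they add boxes to the partition.

Several ingredients are borrowed. The use of semipositive Chern forms of the Hodge bundle follows Keel and Sadun \cite{KS}, and the classes vanishing on the boundary come from \cite{Fa,BSZ}. Following the order of a tensor along a chain of curves is the method of \cite{EH83}. Adding boxes by elliptic curves, and exchanging them by monodromy, goes back to \cite{EH87,EH89}. We have made no attempt to optimize the range in the theorem, and we do not determine all triples $(g,r,d)$ for which the locus is irreducible.

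\section{Preliminaries}

\subsection{Sato Grassmannian}
Put $H=\mb C((z))$ and $H_+=\mb C[[z]]$. We use the algebraic version of the Grassmannian of \cite{SW}, and only its component of index zero. A point is a subspace $W\subset H$ such that the kernel and the cokernel of $W\to H/H_+$ have the same finite dimension.\footnote{Everything below takes place in a finite-dimensional Grassmannian: for large $N$ one replaces $W$ by the image of $W\cap z^{-N}H_+$ modulo $z^NH_+$.} The orders of the elements of $W$ form a sequence $a_1>a_2>\cdots$, and $\mu_i=a_i+i$ is a partition, the \emph{partition of $W$}. We have
\[
\dim(W\cap z^aH_+)=\ell_\mu(a):=\#\{i:\mu_i-i\geq a\}.
\]
The content of the box in row $i$ and column $j$ is $j-i$. Adding a box of content $u$ increases $\ell_\mu(u)$ by one and leaves the other values unchanged. Thus $\nu\subset\mu$ if and only if $\ell_\nu\leq\ell_\mu$, and $\sum_a(\ell_\mu(a)-\ell_\nu(a))=|\mu|-|\nu|$ for any two partitions.

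The subspaces with partition $\mu$ form a Schubert cell $\Sigma_\mu$ of codimension $|\mu|$. Its closure is the union of the cells whose partitions contain $\mu$, and is a normal variety. Near a point of a cell, the Grassmannian with its stratification is the product of this cell and a transversal slice (see \cite{Br}).

Let $W^\perp\subset H\,dz$ be the annihilator of $W$ for the residue pairing. The conormal space of $\Sigma_\mu$ at $W$ is
\[
\Lambda=\sum_a\,(W\cap z^aH_+)\otimes(W^\perp\cap z^{-a}H_+dz).
\]
Take bases $\sigma_i$ of $W$ and $\sigma^*_j$ of $W^\perp$ with decreasing orders. Then the tensors $\sigma_i\otimes\sigma_j^*$ with $(i,j)\in\mu$ form a basis of $\Lambda$. A matrix of rank $p$ has $p$ nonzero entries in distinct rows and columns. A Young diagram containing such entries contains the staircase $(p,p-1,\dots,1)$. Hence a tensor supported on a Young diagram with $b$ boxes has rank at most $\sqrt{2b}$.

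We write a nonzero tensor $t\in H\otimes H\,dz$ as $t=\sum t_{ab}\,x^ay^b\,dy/y$. The rotation of $z$ acts on a term with weight $a+b$. The least weight $s$ that occurs is the \emph{weight} of $t$, and $\gamma_a=t_{a,s-a}$ is the \emph{leading sequence} of $t$. The nonzero elements of $\Lambda$ are the tensors of positive weight in $W\otimes W^\perp$. The leading sequence has at most $\operatorname{rank}t$ nonzero entries, and we consider it up to a scalar factor and a shift of the indices. With this convention the weight and the leading sequence are not affected by a change of coordinate, or by multiplying $t$ by $f(x)/f(y)$.

We call $t\neq0$ an \emph{obstruction} if it vanishes to second order along $x=y$. In that case $\sum\gamma_a=\sum a\gamma_a=0$, so $\gamma$ has at least three nonzero entries.

\subsection{Moduli spaces and the Krichever map}
Let $\mc F_g$ be the moduli space of triples $(C,P,L)$, where $C$ is a smooth curve of genus $g$, $P\in C$, and $L$ has degree $g-1$. It is smooth of dimension $4g-2$.\footnote{Moduli spaces are regarded as stacks, line bundles are rigidified at $P$, and local statements refer to \'etale charts.} Put $L^*=K_C\otimes L^{-1}$. After a choice of a coordinate and a trivialization at $P$, the Krichever map sends $(C,P,L)$ to $W=H^0(C\setminus P,L)$; here $W^\perp=H^0(C\setminus P,L^*)$. The partition $\mu$ of $W$ does not depend on these choices, since $\ell_\mu(a)=h^0(L(-aP))$. We denote by $X_\mu\subset\mc F_g$ the preimage of $\ol\Sigma_\mu$. Each of its components has codimension at most $|\mu|$.

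Every first order deformation of $(C,P,L)$ is obtained by regluing a disk around $P$ by means of an operator $D=f(z)\partial_z+\varphi(z)$ with $f,\varphi\in H$ \cite{ADKP}. The same is true if we mark another point of $C$. A section $\sigma$ of $L(-aP)$ extends to this deformation if and only if $\Res_P(D\sigma\cdot\sigma^*)=0$ for all $\sigma^*\in H^0(L^*(aP))$. A tensor $t=\sum\sigma_i\otimes\sigma_i^*$ in $\Lambda$ therefore defines the covector
\begin{equation}\label{pair}
D\mapsto\sum\Res_P(D\sigma_i\cdot\sigma_i^*).
\end{equation}
These covectors cut out the tangent space of the scheme-theoretic preimage of $\Sigma_\mu$. The covector \eqref{pair} is zero exactly when $\sum\sigma_i\sigma_i^*=\sum\sigma_i'\sigma_i^*=0$, that is, when $t$ is zero or an obstruction.

A point of $\mc F_g$ is \emph{regular} if $\Lambda$ contains no obstruction. This means that the Krichever map is transversal to the cell through the image of the point. At a regular point with partition $\mu$, the variety $X_\mu$ is smooth of codimension $|\mu|$, and $X_\nu$ is normal for every $\nu\subset\mu$. A component of $X_\mu$ is \emph{regular} if its general point is regular and has partition $\mu$.

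\subsection{Cohomology of moduli spaces}
All cohomology is rational. We denote by $\lambda_i$ the Chern classes of the Hodge bundle; up to sign they are the pullbacks of the special Schubert classes \cite{LS}. The cotangent classes of the marked points $x_i$ are denoted by $\psi_i$.

\begin{lem}\label{class}
A closed irreducible subvariety $Z\subset\mc M_{g,n}$ of codimension $c\leq g-3$ has a nonzero class in $H^{2c}(\mc M_{g,n})$.
\end{lem}

\begin{proof}
Let $\ol Z$ be the closure of $Z$ in $\ol{\mc M}_{g,n}$. Let $\mc A$ be the determinant of the bundle with fibers $H^0(\omega_C^2(\sum x_i))$. Its class $13\lambda_1-\delta+\sum\psi_i$ is ample \cite{Co}.

The class $\lambda_g\lambda_{g-1}\psi_1\cdots\psi_n$ vanishes on every boundary divisor. For divisors with a rational tail this holds for dimension reasons, and on the others $\lambda_g\lambda_{g-1}$ vanishes \cite{Fa}. If $[Z]=0$, then $[\ol Z]$ is a sum of classes pushed forward from the normalized boundary divisors \cite[8.2.8]{De}. So it is enough to prove
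\begin{equation}\label{pos}
\int_{\ol Z}\lambda_g\lambda_{g-1}\psi_1\cdots\psi_n\,\mc A^{g-2-c}>0 .
\end{equation}

Expand the sections of $\omega_C^2(\sum x_j)$ at $x_i$, and take the Pl\"ucker coordinate indexed by the orders that occur at a general point of $Z$. All lower Pl\"ucker coordinates vanish on $\ol Z$. Hence a change of the local coordinate multiplies this one by a character, and it is a nonzero section on $\ol Z$ of a bundle of class $w\psi_i-\mc A$ with $w>0$. (This is Arakelov's Wronskian argument.) The Hodge bundle and the $\psi_j$ are nef, so a product of $\lambda_g\lambda_{g-1}$ with nef divisors has nonnegative degree on any subvariety \cite{DPS}. We can therefore replace the factors $\psi_i$ in \eqref{pos}, one at a time, by small positive multiples of $\mc A$ without increasing the integral.

It remains to show that $\int_{\ol Z}\lambda_g\lambda_{g-1}\mc A^{g-2-c+n}>0$. This number can be computed on the smooth part of $Z$, with a Fubini--Study form and the Chern forms of the Hodge metric \cite{Ko}. At a general point of $Z$, let $V=H^0(K_C)$ have an orthonormal basis $\omega_1,\dots,\omega_g$. For $v\in V$ let $\alpha_i(v)$ be the covector on $Z$ defined by the quadratic differential $v\omega_i$. The curvature matrix has entries $\sum_k\alpha_i(\omega_k)\wedge\ol{\alpha_j(\omega_k)}$. Put
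\[
\beta_v=\frac{\sqrt{-1}}{2\pi}\sum_i\alpha_i(v)\wedge\ol{\alpha_i(v)} .
\]
By Wick's formula, the $j$-th Chern form is the mean of $\beta_v^j/j!$ over a standard Gaussian vector $v$; the signs of the determinant come from the anticommutation of one-forms. Thus $\lambda_g\lambda_{g-1}$ is represented by a positive multiple of the mean of $\beta_v^g\wedge\beta_w^{g-1}$ over independent $v$ and $w$. The integrand is nonnegative. It is positive if, for some $v$ and $w$, the space $vV+wV$ has dimension $2g-1$ and injects into the cotangent space of $Z$.

Let $N\subset H^0(K_C^2)$ be the annihilator of the tangent space of $Z$; then $\dim N\leq c$. We need $v,w$ without common zeros such that $N\cap(vV+wV)=0$. The multiplication map $\mb PV\times\mb PV\to\mb PH^0(K_C^2)$ has finite fibers, so $N\cap vV=0$ for general $v$. Since $c\leq g-3$, the curve $C$ is not hyperelliptic. Hence the divisor $\Delta$ of a general $v$ is reduced, and any $g-1$ of its points impose independent conditions on $V$ \cite[Ch.~III]{ACGH}.

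The space $N$ injects into $H^0(K_C^2|_\Delta)$. Choose $\dim N$ points of $\Delta$, forming a set $S$, such that $N$ injects into $H^0(K_C^2|_S)$. Choose $w_0\in V$ vanishing on $S$ and nowhere else on $\Delta$, and $w_1\in V$ with no zero on $S$. Put $w=w_0+\varepsilon w_1$, and consider the bilinear form
\[
(\xi,\omega)\mapsto\varepsilon\sum_{x\in\Delta}\Res_x\frac{\xi\omega}{vw},\qquad\xi\in N,\ \omega\in V .
\]
For small $\varepsilon\neq0$ the differential $w$ has no zero on $\Delta$, and by the residue theorem $N\cap(vV+wV)$ lies in the left kernel of the form. As $\varepsilon\to0$ the form tends to $\sum_{x\in S}\Res_x\xi\omega/(vw_1)$. This limit has no left kernel, because $V\to H^0(K_C|_S)$ is onto. So a small $\varepsilon\neq0$ gives the required $w$.
\end{proof}

We use two facts about stable cohomology. First, in degrees at most $(2g-2)/3$, the ring $H^*(\mc M_{g,n})$ agrees with the polynomial ring on the classes $\kappa_i$ and $\psi_j$ \cite{MW,Lo,Wa}. Second, take a surface of genus $k$ with $n$ punctures and one boundary circle, and close it up to a surface of genus $g$. The induced map on the cohomology of the mapping class groups is an isomorphism in degrees at most $(2k-2)/3$ (Harer stability, see \cite{Wa}).

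\begin{lem}\label{meet}
Let $c\geq1$, and let $Z,Z'\subset\mc M_{g,n}$ be closed irreducible subvarieties of codimension at most $c$.
\begin{enumerate}
\item If $g\geq6c+1$, then $Z\cap Z'\neq\emptyset$.
\item Let $3c+1\leq k<g$, and fix a stable one-pointed curve of genus $g-k$. Let $\iota:\mc M_{k,n+1}\to\ol{\mc M}_{g,n}$ attach it at the last marked point. Then $\iota^{-1}(\ol Z)$ is nonempty, and its components have codimension at most $c$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By Lemma \ref{class}, $[Z]$ and $[Z']$ are nonzero polynomials. Their product lies in the stable range, so it is nonzero.

(2) Let $\widehat{\mc M}$ be the space of curves in $\mc M_{k,n+1}$ with a coordinate disk around the last point, not containing the other points. Opening all nodes by plumbing gives a homotopy in $\ol{\mc M}_{g,n}$ from the composition $\widehat{\mc M}\to\mc M_{k,n+1}\to\ol{\mc M}_{g,n}$ to the stabilization map $\widehat{\mc M}\to\mc M_{g,n}$. The pullback of $[Z]$ by the latter map is nonzero. Hence $\iota^*[\ol Z]\neq0$, and $\ol Z$ meets the image of $\iota$. The bound on the codimension holds because $\ol{\mc M}_{g,n}$ is smooth.
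\end{proof}

\subsection{Transversality of the Krichever map}
A \emph{bridge} is a genus one curve $E$ with two points $P,Q$ such that $Q-P$ is not torsion. We first see how an obstruction crosses a bridge. Fix $s\geq3$. We call a nonzero finite sequence $\gamma$ \emph{balanced} if it is symmetric about a point $b\in\frac12\mb Z$, the numbers $b\pm(s+1)/2$ are integers, and $\gamma$ vanishes at these integers. Note that $\gamma$ has at most one center of symmetry. When we speak of the field generated by a sequence, we scale it so that one entry is $1$.

\begin{lem}\label{ell}
Let $M$ be a line bundle on a bridge $(E,P,Q)$. Let
\[
t\in H^0(E\setminus\{P,Q\},M)\otimes H^0(E\setminus\{P,Q\},M^*)
\]
be an obstruction with weight $s\geq3$ and leading sequence $\gamma$ at $P$. Then its weight at $Q$ is at most $-s$. If it equals $-s$, and $\gamma'$ is the leading sequence at $Q$, then:
\begin{enumerate}
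\item $\gamma'$ is algebraic over the field generated by $\gamma$ and the moduli of $(E,P,Q)$;
\item if these moduli have transcendence degree $2$ over $\mb Q(\gamma)$, then $\gamma$ is balanced and $\gamma'$ is not.
\end{enumerate}
\end{lem}

\begin{proof}
Write $E=\mb C/(\mb Z+\tau\mb Z)$, $P=0$, $Q=\eta$. We may assume that $M$ has degree zero and corresponds to a point $v$. If $v\in\mb Z\eta$ on $E$, we twist by a multiple of $P-Q$ to make $v=0$. Let $\theta$ be the odd theta function. Put $\zeta=\theta'/\theta$, $\phi(x)=\theta(x)/\theta(x-\eta)$, $w_a=v+a\eta$, and
\[
\sigma_a=\phi(x)^a\,\frac{\theta(x-w_{a+1})}{\theta(x-\eta)},\qquad
\sigma_a^*=\phi(y)^a\,\frac{\theta(y+w_{-a-1})}{\theta(y-\eta)}\,dy .
\]
These sections have order $a$ at $P$ and $-a-1$ at $Q$. The only exception is that for $v=0$ we have $\sigma_0=\sigma_{-1}=1$ and $\sigma_0^*=\sigma_{-1}^*=dy$. By Riemann--Roch, the distinct ones form bases of the two spaces of sections, with distinct orders at $P$ and distinct orders at $Q$.

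A product of two non-exceptional basis elements has opposite weights at $P$ and $Q$. At least three terms of $t$, in distinct rows and columns, have weight $s$ at $P$, and one of them is such a product. This proves the inequality. In the case of equality, inspection of the two weights of each product gives
\[
t=\sum_ae_a\,\sigma_a\otimes\sigma^*_{s-1-a}.
\]
Up to scalars, and reversing the order of the indices at $Q$,
\[
\gamma_a=e_a\theta(w_{a+1})\theta(w_{a-s}),\qquad\gamma_a'=e_a\theta(w_a)\theta(w_{a-s+1}).
\]

Put $f_a(x)=\theta(x-w_{a+1})\theta(x+w_{a-s})$. That $t$ is an obstruction means $\sum e_af_a=0$ and
\[
\frac{\phi'}{\phi}\sum ae_af_a+\sum e_a\theta'(x-w_{a+1})\theta(x+w_{a-s})=0 .
\]
The second sum is entire, so $\sum ae_af_a$ vanishes at $0$ and at $\eta$. A nonzero combination of the $f_a$ has two zeros on $E$, with sum $(s+1)\eta\neq\eta$. Hence $\sum ae_af_a=0$, and we obtain
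\begin{equation}\label{two}
\sum e_a\theta'(x-w_{a+1})\theta(x+w_{a-s})=0,\qquad\sum e_a\theta(x-w_{a+1})\theta'(x+w_{a-s})=0 .
\end{equation}
Adding the first identity, $-s$ times the second, and the derivative of $\sum ae_af_a$, we get
\begin{equation}\label{three}
\sum e_a\bigl[(a+1)\theta'(x-w_{a+1})\theta(x+w_{a-s})+(a-s)\theta(x-w_{a+1})\theta'(x+w_{a-s})\bigr]=0 .
\end{equation}
Let $d_j=\gamma_{j-1}-\gamma_{j+s}$. The Laurent polynomial $d(u)=\sum d_ju^j=(u-u^{-s})\sum\gamma_au^a$ is nonzero, and $\sum d_j=\sum jd_j=0$.

Suppose that $v\notin\mb Z\eta$. We evaluate at $x=0$ the sum of the identities \eqref{two}, the identity \eqref{three}, and the derivative of the difference of the identities \eqref{two}. This gives
\begin{equation}\label{crit}
\sum d_j\zeta(w_j)=0,\qquad\sum jd_j\zeta(w_j)=0,\qquad\sum d_j\frac{\theta''}{\theta}(w_j)=0 .
\end{equation}
The first equation leaves finitely many values of $v$ on $E$, and $\gamma$ and $v$ determine $t$.

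Suppose that $v=0$. Then $\gamma_{-1}=\gamma_s=0$. With sums over the nonzero entries of $\gamma$, the values of \eqref{two} at $x=0$ are
\begin{equation}\label{ends}
\sum\gamma_a\zeta((a+1)\eta)=e_{-1}\theta'(0)\theta((s+1)\eta),\qquad
\sum\gamma_a\zeta((s-a)\eta)=e_s\theta'(0)\theta((s+1)\eta).
\end{equation}
So $\gamma$ determines $t$ again.

Taking shifts into account, only countably many pairs $(M,\gamma')$ are possible for given $\gamma$ and $(E,P,Q)$. The automorphisms of $\mb C$ fixing these data permute them. Hence $M$ and $\gamma'$ are algebraic over the data, which proves (1).

Assume now the hypothesis of (2), and let $F$ be the algebraic closure of $\mb Q(\gamma)$. Conjugating by automorphisms of $\mb C$ over $F$, we obtain a tensor of the same kind, with the same $\gamma$, on every bridge that is generic over $F$.

Let $v=0$. The value of \eqref{three} at $x=0$ is $\sum_{j\neq0}jd_j\zeta(j\eta)=0$, and this must hold identically in $\eta$. The functions $\zeta(j\eta)$, $j\geq1$, are linearly independent, as one sees from their poles. Also $d_0=0$. Therefore $d(1/u)=-d(u)$, which means that $\gamma_a=\gamma_{s-1-a}$. So $\gamma$ is balanced.

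By \eqref{ends} we have $e_{-1}=e_s$, so $\gamma'$ is symmetric about $(s-1)/2$ as well. If $e_{-1}$ were zero, the first sum in \eqref{ends} would vanish identically, and $\gamma$ would have a second center at $-1$. Hence $\gamma'_{-1}\neq0$, and $\gamma'$ is not balanced.

It remains to exclude the case $v\notin\mb Z\eta$. Put $E$ in Legendre form, and let $v_1,\dots,v_n$ be the conjugates of $v$ over the field generated by $F$, the Legendre parameter and $\eta$. They all satisfy \eqref{crit}. Their sum is a rational function of $\eta$, and the generic elliptic curve has endomorphism ring $\mb Z$. So $\sum v_i=a\eta+b$, where $a$ is a fixed integer and $b$ depends only on $E$.

Put $q=e^{2\pi i\tau}$, $u=e^{2\pi i\eta}$ and $X_i=e^{2\pi iv_i}$, with $|q|^{1/2}\leq|X_i|\leq|q|^{-1/2}$. Let $q\to0$ along a sequence of curves generic over $F$. Fix $u$ outside a countable set, so that all these bridges are generic, $u$ is not a root of unity, and $d(u)d(1/u)\neq0$. By the heat equation and the product formula for $\theta$, the last equation of \eqref{crit} reads
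\[
X_id(u)+X_i^{-1}d(1/u)=O(|q|^{1/2})\max(|X_i|,|X_i|^{-1}).
\]
Hence $X_i^2\to f(u):=-d(1/u)/d(u)$. For two values $u$ and $u'$, the ratio of the products $\prod X_i$ is $(u/u')^a$ times a power of $q$. This ratio stays bounded away from $0$ and $\infty$, so the power of $q$ is eventually trivial. It follows that $f(u)^nu^{-2a}$ is constant, and so $f(u)=\beta^2u^l$ for some $\beta\in\mb C^*$ and $l\in\mb Z$.

Write $u=z^2$. After changing the sign of $\beta$ if necessary, $\beta z^l$ is a limit point of $X_1$ for uncountably many $z$. Put $D_{l+2j}=d_j$, and $D_i=0$ for the other indices. The first two equations of \eqref{crit} give in the limit the identities
\[
\sum_iD_i\frac{\beta z^i}{1-\beta z^i}=0,\qquad\sum_iiD_i\frac{\beta z^i}{1-\beta z^i}=0 .
\]
(No denominator with $D_i\neq0$ tends to zero: at most one could, and the first sum would then be unbounded.) Take the least $i>0$ with $(D_i,D_{-i})\neq(0,0)$; it exists since $\sum D_i=0$. The coefficients of $z^i$ in the expansions at $z=0$ give $\beta D_i-\beta^{-1}D_{-i}=0$ and $\beta D_i+\beta^{-1}D_{-i}=0$. This is a contradiction.
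\end{proof}

In the next lemma we allow a double pole at a second marked point, as this will be needed once.

\begin{lem}\label{trans}
Let $c\geq1$, $p\geq3$ and $g\geq14cp$, and let $Z\subset\mc M_{g,2}$ be irreducible of codimension at most $c$. Then for a general $(C,P,R)\in Z$ and every $L$ of degree $g-1$, the space
\[
H^0(C\setminus P,L)\otimes H^0(C\setminus P,L^*(2R))
\]
contains no obstruction of rank at most $p$ and of positive weight at $P$.
\end{lem}

\begin{proof}
We may assume that $c$ and $p$ are integers. The curves having such an obstruction form a constructible set; suppose that it is dense in $Z$. Put $k=3c+1$ and $m=g-k$. Choose bridges $(E_i,P_i,Q_i)$, $1\leq i\leq m$, whose $2m$ moduli are algebraically independent over $\mb Q$, and glue $Q_i$ to $P_{i+1}$. By Lemma \ref{meet}, $\ol Z$ contains a curve obtained by attaching at $Q_m$ a smooth curve $C_0$ of genus $k$, which carries both marked points.

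Take an arc through this point, make a base change, and resolve the singularities. We get a regular surface over $\mb C[[\varepsilon]]$ with a line bundle $\mc L$ and an obstruction $t$ of the stated kind on the generic fiber. The special fiber is the chain $E_1,\dots,E_m,C_0$, possibly with rational curves inserted at the nodes.

For a component $Y$ of the special fiber, the order along $Y$ defines lattices in the two spaces of sections spanned by the factors of $t$. Let $n_Y$ be the integer for which $\varepsilon^{-n_Y}t$ is primitive in the tensor product of these lattices. Its reduction $t_Y$ is an obstruction on $Y$ of rank at most $p$, regular away from the nodes and the marked points.

Let $Y$ and $Y'$ meet at a node with local equation $xx'=\varepsilon$, where $x$ is the coordinate on $Y$. Expand $t=\sum t_{ab}\,x^ay^b\,dy/y$ with $t_{ab}\in\mb C((\varepsilon))$. Then
\[
n_Y=\min\operatorname{ord}t_{ab},\qquad n_{Y'}=\min(\operatorname{ord}t_{ab}+a+b).
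\]
The weight $s$ of $t_Y$ at the node is the least value of $a+b$ among the terms attaining the first minimum. The weight $s'$ of $t_{Y'}$ is the least value of $-a-b$ among the terms attaining the second. Hence $n_{Y'}\leq n_Y+s$ and $n_Y\leq n_{Y'}+s'$, so $s+s'\geq0$. If $s+s'=0$, the same terms give both leading sequences, which then agree up to reversal.

Let $s_Y$ be the weight of $t_Y$ at the left special point of $Y$; on $E_1$ this point is $P_1$. For $Y\neq C_0$, let $-s_Y'$ be the weight at the right special point. We have just shown that $s'_Y\leq s_{Y'}$ when $Y'$ follows $Y$. The obstruction $t_{E_1}$ is regular at $P_1$, so $s_{E_1}\geq3$. On the bridges, $s_Y\leq s_Y'$ by Lemma \ref{ell}. On a rational component $t_Y$ is a Laurent polynomial, so again $s_Y\leq s_Y'$; in the case of equality it is homogeneous, and its two leading sequences agree up to reversal.

On $C_0$, expand $t_{C_0}$ in bases that have distinct orders at the node and distinct orders at $P$. The product of the two factors of any term is a nonzero differential. It has at most a double pole at $R$ and no other poles, and it vanishes to order at least $s_{C_0}-1$ at the node. Hence $s_{C_0}\leq2k+1$.

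The weights thus form a nondecreasing sequence between $3$ and $2k+1$. At most $2k-2$ bridges have $s_Y<s'_Y$. The other bridges fall into at most $2k-1$ runs of consecutive bridges, according to the common value of $s_Y$ and $s'_Y$. Within a run, the outgoing leading sequence of each bridge is the incoming one of the next.

Let $\delta_i$ be the transcendence degree of the incoming sequence of $E_i$ over the field generated by the moduli of $E_1,\dots,E_{i-1}$. The sequence has at most $p$ nonzero entries, satisfies two rational linear relations and is taken up to a scalar, so $\delta_i\leq p-3$. Within a run we have $\delta_{i+1}\leq\delta_i$ by Lemma \ref{ell}(1). The inequality is strict unless the moduli of $E_i$ have transcendence degree $2$ over the incoming sequence. By Lemma \ref{ell}(2) this exception cannot occur for two consecutive bridges of a run. So a run has at most $2p-5$ bridges, and
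\[
g\leq k+(2k-2)+(2k-1)(2p-5)\leq(6c+1)(2p-3)<14cp,
\]
a contradiction.
\end{proof}

\begin{lem}\label{reg}
Let $Y\subset\mc F_g$ be an irreducible subvariety whose general point has partition $\mu$, and let $b,c\geq1$. Suppose that $Y$ has codimension at most $\mu_1+b$, that its image in $\mc M_{g,1}$ has codimension at most $c$, and that $g\geq14c\,(2+\sqrt{2b+2})$. Then the general point of $Y$ is regular, and $|\mu|\leq\operatorname{codim}Y$.
\end{lem}

\begin{proof}
Choose a diagram $\nu\subset\mu$ consisting of the first row and $\min(b+1,|\mu|-\mu_1)$ other boxes. The tensors supported on $\nu$ have rank at most $1+\sqrt{2b+2}$. By Lemma \ref{trans}, applied to the preimage in $\mc M_{g,2}$ of the image of $Y$, none of them is an obstruction at a general point of $Y$. So they give $|\nu|$ independent covectors \eqref{pair}, all conormal to $Y$. Hence $|\nu|\leq\operatorname{codim}Y\leq\mu_1+b$, which forces $\nu=\mu$.
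\end{proof}

\section{Irreducibility properties of the Krichever map}

Let $\mc W^r_{g,d}$ be the moduli space of pairs $(C,L)$ with $\deg L=d$ and $h^0(L)\geq r+1$. Its image in $\mc M_g$ is $\mc M^r_{g,d}$. As before, $r\geq1$ and $g-d+r\geq2$.

To compare different genera we enlarge $\mc F_g$. Consider chains $C_0\cup\dots\cup C_m$ of smooth curves of positive genera $g_i$, in which $Q_{i-1}\in C_{i-1}$ is glued to $P_i\in C_i$ and the marked point is $P=Q_m\in C_m$. Such curves form an open subset of $\ol{\mc M}_{g,1}$. The line bundles of multidegree $(g_0-1,g_1,\dots,g_m)$ form a smooth proper family $\ol{\mc F}_g$ over it. Closures of subvarieties of $\mc F_g$ will be taken in $\ol{\mc F}_g$.

We write the restrictions of such a bundle as $L_0$ on $C_0$ and $L_i(P_i)$ on $C_i$, $i\geq1$, so that $\deg L_i=g_i-1$ for all $i$. Twisting by the components of the reducible fibers, we extend $L(-aP)$ locally to a bundle $\mc L_a$ whose restrictions are $L_0(-aQ_0)$ and $L_i(P_i+aP_i-aQ_i)$. Restricting sections to $C_0,C_1,\dots$ in turn, we see that every point of $\ol X_\mu$ satisfies
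\begin{equation}\label{semi}
\ell_\mu(a)\leq h^0(\mc L_a)\leq h^0(L_0(-aQ_0))+\sum_{i\geq1}h^0(L_i(aP_i-aQ_i)).
\end{equation}
If $C_i$ is a bridge, its term equals $1$ for at most one value $a=u$ and is zero otherwise. We then say that $L_i$ has \emph{label} $u$. The label determines $L_i$.

\begin{thm}\label{main}
Suppose that $\rho<0$ and $\max(r+1,g-d+r)\geq5\cdot10^6|\rho|^3$. Then $\mc M^r_{g,d}$ is irreducible of codimension $-\rho$ in $\mc M_g$.

More precisely, exactly one component of $\mc W^r_{g,d}$ has an image of codimension at most $-\rho$. This component has dimension $3g-3+\rho$, and its general line bundle has exactly $r+1$ sections.
\end{thm}

\begin{proof}
We begin with partitions having a long first row.

\begin{lem}\label{row}
Let $\alpha$ be a partition with $|\alpha|\geq h$ and $|\alpha|-\alpha_1\leq e$, where $e\geq1$. If $h\geq140\,e^{3/2}$, then $X_\alpha\subset\mc F_h$ has at most one regular component.
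\end{lem}

Let $A$ be a regular component. Put $a_1=\alpha_1-1$ and $j=h-\alpha_1$. At a general point of $A$, the bundle $L(-a_1P)$ has degree $j$ and a unique section $\sigma_1$, up to a scalar. Its divisor $D$ does not contain $P$, and $0\leq j\leq e$. Since $L=\mc O(a_1P+D)$, the fibers of $A$ over $\mc M_{h,1}$ have dimension at most $j$. Hence the image of $A$ has codimension at most $e$. Note that
\begin{equation}\label{num}
14\cdot2e\,(2+\sqrt{6e+2})\leq140\,e^{3/2}\leq h .
\end{equation}

We claim that $D$ is reduced at a general point of $A$. Otherwise, marking a multiple point $R$ of $D$, we get a family of quadruples $(C,P,R,L)$ of dimension $\dim A=4h-2-|\alpha|$. Its image in $\mc M_{h,2}$ has codimension at most $e+1$. The section $\sigma_1$ of $L(-a_1P-2R)$ persists along this family. So the tangent vectors of the family are annihilated by the covectors \eqref{pair} coming from
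\[
\Lambda+\sigma_1\otimes H^0(L^*(a_1P+2R)).
\]
This space has dimension $|\alpha|+2$. Its nonzero elements have positive weight at $P$ and rank at most $1+\sqrt{2e}$. By Lemma \ref{trans} and \eqref{num} it contains no obstruction. The space of all quadruples has dimension $4h-1$, so our family has dimension at most $4h-3-|\alpha|$. This contradiction proves the claim.

Ordering the points of $D$, we obtain a closed irreducible subvariety $\widehat A\subset\mc M_{h,j+1}$ of codimension $|\alpha|-\alpha_1\leq e$. It is mapped into $A$ by
\[
(C,P,x_1,\dots,x_j)\mapsto\bigl(C,P,\mc O(a_1P+\textstyle\sum x_i)\bigr).
\]
Let $A'$ be a second regular component. By Lemma \ref{meet}, $\widehat A\cap\widehat A'$ is nonempty. Take one of its components, which has codimension at most $2e$, and let $Y\subset A\cap A'$ be its image. The fibers of the map above have dimension at most $j\leq e$. So $Y$ has codimension at most $\alpha_1+3e$ in $\mc F_h$, and its image in $\mc M_{h,1}$ has codimension at most $2e$. By Lemma \ref{reg} and \eqref{num}, the general point of $Y$ is regular. The variety $X_\alpha$ is normal there, so only one of its components passes through this point. Hence $A=A'$, and Lemma \ref{row} is proved.

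\medskip
The next lemma passes from genus $h$ to genus $h+1$.

\begin{lem}\label{step}
Let $A$ be a regular component of $X_\nu\subset\mc F_h$, and let $\mu$ be obtained from $\nu$ by adding a box $B$ of content $u$. Consider the points of $\ol{\mc F}_{h+1}$ that consist of a regular point of $A$ with partition $\nu$ and a bridge with label $u$. At most one component of $X_\mu$ has such a point in its closure. If it exists, it is regular and its closure contains all such points.
\end{lem}

We denote this component, when it exists, by $A*B$. To prove the lemma, let $x$ be one of the points in question. On its curve there is an exact sequence
\[
0\to L_1(aP_1-aQ_1)\to\mc L_a\to L_0(-aQ_0)\to0 .
\]
For $a\neq u$ the first term has no cohomology, so $h^0(\mc L_a)=\ell_\nu(a)$. Since $B$ can be added to $\nu$, we have $\ell_\nu(u)=\ell_\nu(u+1)$. Thus all sections of $L_0(-uQ_0)$ vanish at $Q_0$ and extend by zero to the bridge. So $h^0(\mc L_u)=\ell_\nu(u)+1$, and $h^0(\mc L_a)=\ell_\mu(a)$ for every $a$.

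Near $x$, represent the cohomology of each $\mc L_a$ by a matrix vanishing at $x$, and let $\mc X$ be the zero scheme of these matrices. Away from the boundary, $\mc X$ is the preimage of $\Sigma_\mu$, and its support is $X_\mu$. Let $\varepsilon=0$ be the equation of the boundary. A tangent vector to $\mc X\cap\{\varepsilon=0\}$ at $x$ is a deformation of the two components, with their points and bundles, to which all sections of all $\mc L_a$ extend.

The exact sequence shows that all sections of $L_0(-aQ_0)$ extend for $a\neq u$. The same follows for $a=u$ from the case $a=u+1$. So the deformation of $(C_0,Q_0,L_0)$ is tangent to $A$. The section of $\mc L_u$ supported on the bridge extends too. The first order term of the extension on $C_0$ is a section of $L_0(-uQ_0)$, so it vanishes at $Q_0$. Hence the extension vanishes at the node, and $L_1(uP_1-uQ_1)$ stays trivial. The deformation of $L_1$ is therefore determined by that of the bridge. We conclude that
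\[
\dim T_x\mc X\leq\dim A+2+1=4(h+1)-2-|\mu| .
\]

Every component of $X_\mu$ has at least this dimension. So if $x$ lies in the closure of a component $Y$, then $\mc X$ is smooth of this dimension at $x$ and coincides with $\ol Y$ near $x$. In particular $Y$ is regular, and it is the only such component for the point $x$. The divisor $\ol Y\cap\{\varepsilon=0\}$ has dimension $\dim A+2$, and near $x$ it lies in the irreducible family $A\times\mc M_{1,2}$ with label $u$. Hence $\ol Y$ contains this whole family. This proves Lemma \ref{step}.

\begin{lem}\label{chain}
Let $Y$ be a component of $X_\mu\subset\mc F_{h+m}$. Suppose that $\ol Y$ contains a point $x$ consisting of a regular point $y\in\mc F_h$ with partition $\nu$ and of $m$ bridges, and that $|\mu|\geq|\nu|+m$. Then the bridges have labels $u_1,\dots,u_m$, and
\[
Y=A*B_1*\dots*B_m,
\]
where $A$ is the component of $X_\nu$ through $y$ and $B_i$ has content $u_i$.
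\end{lem}

Summing \eqref{semi} over $a$, we see that all bridges have labels and that \eqref{semi} consists of equalities at $x$. At a nearby point of $\ol Y$ some of the nodes may be smoothed. By semicontinuity, the term of each component in \eqref{semi} is then at most the sum of the terms of the components to which it specializes at $x$. Since the total is at least $\ell_\mu(a)$, it equals this sum.

Let $\varepsilon_1,\dots,\varepsilon_m$ be the smoothing parameters of the nodes. Near $x$, the set $\ol Y\cap\{\varepsilon_1=\dots=\varepsilon_m=0\}$ lies in $A\times\mc M_{1,2}^m$. The latter has dimension
\[
4h-2-|\nu|+2m\leq\dim Y-m .
\]
It follows that each component of $\ol Y\cap\{\varepsilon_i=0\}$ through $x$ has dimension $\dim Y-1$ and lies in no other divisor $\{\varepsilon_l=0\}$.

We argue by induction on $m$, the case $m=0$ being clear. Take such a component for $i=m$. Its general point consists of a point of $\mc F_{h+m-1}$ and a genus one curve whose bundle is determined by $u_m$. The partition $\mu^-$ of the first point is $\mu$ with a box $B_m$ of content $u_m$ removed. These first points form a family of dimension at least $\dim Y-3$, whose closure contains the point obtained from $x$ by deleting the last bridge. By induction, a component of $X_{\mu^-}$ containing this family is $Y^-=A*B_1*\dots*B_{m-1}$. It is regular, so $\dim Y^-\leq\dim Y-3$. Comparing dimensions, we see that $\ol Y$ contains $Y^-\times\mc M_{1,2}$ with label $u_m$. So $Y=Y^-*B_m$, and Lemma \ref{chain} is proved.

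\begin{lem}\label{swap}
Let $A$ be a regular component of $X_\nu$, and let $B\neq B'$ be two boxes each of which can be added to $\nu$. If $A*B*B'$ exists, then $A*B'*B$ exists and is the same component.
\end{lem}

Let $u,u'$ be the contents of $B,B'$, and put $e=u-u'$; then $|e|\geq2$. Let $\mc B$ be the family of two-pointed genus two curves $(C,P,Q)$ with a bundle $M$ of degree one such that $M(uP-uQ)$ and $M(u'P-u'Q)$ both have sections. Its fibers over $\mc M_{2,2}$ are intersections of two translates of the theta divisor. On a chain of two bridges these translates meet transversally in two points, with labels $(u,u')$ and $(u',u)$. So near such a chain, $\mc B$ extends to an \'etale double cover of the moduli space.

We check that only one component of $\mc B$ dominates $\mc M_{2,2}$. Fix $C$, with hyperelliptic involution $\iota$. If the two sections vanish at $x$ and $x'$, then $x+\iota x'\sim K_C+e(P-Q)$. So over $C\times C$, the family $\mc B$ is generically the pullback of the double cover $C\times C\to\Pic^2C$ by the surjective map
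\[
f(P,Q)=K_C+e(P-Q).
\]
That cover is simply branched along the curve $\{2x:x\in C\}$, of class $4\Theta$. The map $f$ is \'etale away from the curves $P=Q$ and $P=\iota Q$. It contracts the first, and maps the second to a curve of class $4e^2\Theta$. Hence $f$ is \'etale over a general point of the branch curve. The pulled back double cover is thus ramified along a divisor, and so it is irreducible.

Put $Y=A*B*B'$. By Lemma \ref{step}, $\ol Y$ contains a point $x$ consisting of a general point $y\in A$ and two bridges with labels $(u,u')$. As in the proof of Lemma \ref{chain}, a component of $\ol Y\cap\{\varepsilon_1=0\}$ through $x$ has dimension $\dim Y-1=\dim A+5$, and its general point lies in $A\times\mc B$. It is therefore the closure of the product of $A$ and the dominant component of $\mc B$. So $\ol Y$ also contains the point consisting of $y$ and the same bridges with labels $(u',u)$. Lemma \ref{chain} gives $Y=A*B'*B$, which proves Lemma \ref{swap}.

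\medskip
We can now prove the theorem. Put $c=-\rho$ and $n=g-d+r$. By Serre duality we may assume $n\geq r+1$, so that $n\geq5\cdot10^6c^3$. Let $\mu$ be the rectangle with $r+1$ rows of length $n$; then $|\mu|=g+c$. The map $L\mapsto L((r+1-n)P)$ identifies $X_\mu\subset\mc F_g$ with the pullback of $\mc W^r_{g,d}$ to $\mc M_{g,1}$.

The locus $\mc M^r_{g,d}$ is nonempty, because $\rho\geq3-g$ \cite[Theorem A]{Pf}. Each of its components has codimension at most $c$ \cite{St} and is the image of a component of $X_\mu$. So it suffices to show that at most one component $Y$ of $X_\mu$ has an image $Z\subset\mc M_g$ of codimension at most $c$, and that $Y$ is regular.

Put $k=500c^2$ and $m=g-k$, and fix a chain of $m$ bridges. By Lemma \ref{meet}, the curves $(C_0,Q_0)\in\mc M_{k,1}$ that give a point of $\ol Z$ when this chain is attached form a nonempty set, whose components have codimension at most $c$. The image of $Y$ in $\mc M_{g,1}$ is the whole preimage of $Z$, and $\ol{\mc F}_g$ is proper over its base. So all these curves, marked at $Q_m$, lift to $\ol Y$.

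The points $(C_0,Q_0,L_0)$ of these lifts include an irreducible subvariety of $\mc F_k$ whose image in $\mc M_{k,1}$ has codimension at most $c$. Its own codimension is at most $k+c$. We have
\[
14c\,(2+\sqrt{2k+2c+2})\leq k,
\]
so Lemma \ref{reg} applies with $b=k+c$. The general point of the subvariety is regular, and its partition $\nu$ satisfies $|\nu|\leq k+c=|\mu|-m$. By Lemma \ref{chain}, $\nu\subset\mu$, $|\nu|=k+c$, and
\begin{equation}\label{prod}
Y=A*B_1*\dots*B_m
\end{equation}
for a regular component $A$ of $X_\nu\subset\mc F_k$. In particular $Y$ is regular.

Any two orders in which the boxes of $\mu\setminus\nu$ can be added to $\nu$ are connected by exchanges of consecutive boxes, through admissible orders. By Lemma \ref{swap}, the formula \eqref{prod} therefore holds for every admissible order.

Let $Y'$ be a second such component, obtained in the same way from $A'\subset X_{\nu'}$. Let $\alpha$ be the union of $\nu$, $\nu'$ and the first row of $\mu$, and put $h=|\alpha|-c$. In the expressions \eqref{prod} for $Y$ and $Y'$, add the boxes of $\alpha$ first, and then the boxes of $\mu\setminus\alpha$ in one and the same order. After the first stage we have two regular components of $X_\alpha\subset\mc F_h$. Moreover
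\[
|\alpha|-\alpha_1\leq2(k+c)\leq1002c^2,\qquad h\geq n-c\geq140\,(1002c^2)^{3/2}.
\]
By Lemma \ref{row} these two components coincide. By the uniqueness in Lemma \ref{step} they remain equal as the other boxes are added. Hence $Y=Y'$.
\end{proof}

Since $(r+1)(g-d+r)>g$, we obtain a statement that does not involve $r$ and $d$.

\begin{cor}
If $\rho<0$ and $g\geq25\cdot10^{12}\rho^6$, then $\mc M^r_{g,d}$ is irreducible of codimension $-\rho$.
\end{cor}

The theorem also applies to embedded curves.

\begin{cor}
Under the hypotheses of Theorem \ref{main}, at most one component of the Hilbert scheme of smooth irreducible nondegenerate curves of degree $d$ and genus $g$ in $\mb P^r$ has an image of dimension at least $3g-3+\rho$ in $\mc M_g$.
\end{cor}

\begin{proof}
For such a component, the pairs $(C,\mc O_C(1))$ lie in the distinguished component of $\mc W^r_{g,d}$, and they are dense in it for dimension reasons. So the general curve is linearly normal. The component is then the closure of the irreducible family of all embeddings given by the general points of the distinguished component.
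\end{proof}

Finally, Lemma \ref{row} applies directly to the Weierstrass cycles considered in \cite{LS}. The weight of a numerical semigroup with gaps $n_1<\dots<n_g$ is $\sum(n_i-i)$.

\begin{thm}
Let $S$ be a Weierstrass semigroup of genus $g$ and weight $w\geq1$. If $g\geq140\,w^{3/2}$, then the pointed curves with semigroup $S$ form an irreducible subvariety of codimension $w$ in $\mc M_{g,1}$.
\end{thm}

\begin{proof}
For such a pointed curve, the partition $\alpha$ of $L=\mc O((g-1)P)$ depends only on $S$, and it determines $S$. It satisfies $\alpha_1=g$ and $|\alpha|=g+w$. Since $\alpha_1=g$, every point of $X_\alpha$ has $L=\mc O((g-1)P)$. So $X_\alpha$ is identified with a closed subset of $\mc M_{g,1}$, in which our locus is open. Each component of $X_\alpha$ has codimension at most $g+w$ in $\mc F_g$, hence at most $w$ in $\mc M_{g,1}$. By Lemma \ref{reg}, with $b=c=w$, each component is regular. By Lemma \ref{row} there is only one.
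\end{proof}

Theorem \ref{main} does not assert that $\mc W^r_{g,d}$ itself is irreducible. Our argument says nothing about components of $\mc W^r_{g,d}$ lying over loci of large codimension, such as curves of small gonality. Their images are contained in the unique component of $\mc M^r_{g,d}$.

\end{document}
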